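# The Erdős–Fajtlowicz–Staton conjecture holds up to an additive error of one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős, Fajtlowicz and Staton conjectured that every $n$-vertex graph has a regular induced subgraph of order $\omega(\log n)$. We prove that every $n$-vertex graph has an induced subgraph of order $\omega(\log n)$ whose degrees differ by at most one. We obtain exact regularity when the densities between large vertex sets stay below $1/2$ by a fixed margin.

## 1. Introduction

Let $f(n)$ be the largest integer such that every $n$-vertex graph has a regular induced subgraph on at least $f(n)$ vertices. Ramsey's theorem gives $f(n)=\Omega(\log n)$. Erdős, Fajtlowicz and Staton conjectured that $f(n)/\log n\to\infty$; see [1] and [7, Conjecture 4.1].

The best known results are as follows.

- No lower bound of larger order than Ramsey's is known. It is even open whether $f(n)$ exceeds the inverse Ramsey function by an unbounded amount [8].
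- Dyson and McKay [8] proved $f(n)\le(\sqrt{2e}+o(1))\sqrt n$, improving bounds of Bollobás and of Alon, Krivelevich and Sudakov.
- Alon, Krivelevich and Sudakov [1] found induced subgraphs of order $n^{\Omega(\varepsilon^2/\log(1/\varepsilon))}$ whose degrees agree up to a *factor* $1+\varepsilon$.

To my knowledge, no superlogarithmic bound was known for any fixed *additive* error. We prove one for error $1$.

**Theorem 1.** For every $K$ and all sufficiently large $n$, every $n$-vertex graph has an induced subgraph on at least $K\log n$ vertices whose maximum and minimum degrees differ by at most $1$.

Write $e(A,B)$ for the number of adjacent pairs in $A\times B$.

**Theorem 2.** Fix $K$ and $0<\iota\le1/2$, and let $n$ be sufficiently large. Suppose an $n$-vertex graph satisfies $e(A,B)\le(\frac12-\iota)|A||B|$ whenever $|A|,|B|\ge n^{1-\iota}$. Then it has a regular induced subgraph on at least $K\log n$ vertices.

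Theorem 2 proves the conjecture for these graphs and their complements. For general graphs the conjecture remains open: Theorem 1 falls short of it by $1$, because of a parity obstruction described at the end.

**Method.** We start from the bounded-size discrepancy argument of Kang, Patel and Regts [11, Theorem 4], which builds on work of Erdős and Spencer. When a set is much smaller than the host graph, many vertices have atypical neighbourhoods in it, and for sets of logarithmic size the deviation is linear. Following Erdős and Pach, they turn discrepancy into a degree condition by testing a potential against single-vertex changes.

Section 5 uses a weighted, two-sided version of this argument to bring all degrees within $O(1)$ of each other. Boundedly many further vertices reduce the error to $1$ (Section 3). An absorber then repairs the degrees of those further vertices (Section 4).

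**Tools.** We use the inequalities of Hoeffding and Khintchine, the Sauer–Shelah lemma, and the following results.

- **Erdős–Szemerédi [9].** For fixed $\varepsilon\in(0,1/2)$, a large $M$-vertex graph of density at most $\varepsilon$ or at least $1-\varepsilon$ has a clique or independent set of order $\Omega\big(\log M/(\varepsilon\log(1/\varepsilon))\big)$, with an absolute implied constant.
- **Regular subsets [6, Section 5.2].** For every $\eta>0$, every graph has a vertex subset $U$ of proportion $\Omega_\eta(1)$ such that $|e(A,B)-p|A||B||\le\eta|U|^2$ for all $A,B\subseteq U$, where $p=e(U,U)/|U|^2$. We call the graph on $U$ *$\eta$-regular*.
- **Balog–Szemerédi–Gowers [13].** Let $\Lambda\ge2$. If a finite subset $A$ of an abelian group has at least $|A|^3/\Lambda$ additive quadruples, then some $A'\subseteq A$ has $|A'|\ge\Lambda^{-O(1)}|A|$ and $|A'+A'|\le\Lambda^{O(1)}|A'|$.
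- **Polynomial Freiman–Ruzsa [10].** If the group has exponent dividing $g$ and $|A+A|\le\Lambda|A|$, then $A$ is covered by $(2\Lambda)^{O(g^3)}$ cosets of a subgroup of order at most $|A|$.

**Notation.** Logarithms are binary. Parameters called constants are fixed as $n\to\infty$, and "whp" means with probability $1-o(1)$. The adjacency indicator is $a(u,v)$. For a list $P$ of vertices, $d_P(y)$ is the number of its entries adjacent to $y$. An *atom* of a list is the set of vertices with a given adjacency pattern to it.

## 2. Reduction to rich graphs

Let $G$ have vertex set $V$, with $|V|=n$. A vertex $y$ *splits* a probability measure $\mu$ on $V$ if $\rho\le\mu(N(y))\le1-\rho$. It splits a set if it splits the uniform measure on that set.

Call $G$ *$(\rho,c)$-rich* if every $\mu$ with $\max\mu\le n^{c-1}$ is split by all but at most $n^{1-c}$ vertices. Call $G$ *biased* if $e(A,B)\le(\frac12-\iota)|A||B|$ whenever $|A|,|B|\ge n^{1-c}$. In the biased case, all constants may also depend on $\iota$.

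**Proposition 3.** For $K\ge1$ and $\rho,c\in(0,1/10]$ there is $\eta>0$ such that the following holds. Every sufficiently large $(\rho,c)$-rich $\eta$-regular graph has an induced subgraph on at least $K\log n$ vertices whose degrees differ by at most $1$. If the graph is biased, the subgraph can be taken regular.

*Proof of Theorems 1 and 2 from Proposition 3.* The argument follows Kwan and Sudakov [12]. For Theorem 1, put $\iota=1/2$. Let the original graph have $n_0$ vertices. We may assume it has no clique or independent set of order at least $K\log n_0$.

By Erdős–Szemerédi, there is $\varepsilon_0\in(0,1/2)$ such that every set of at least $\sqrt{n_0}$ vertices has density in $[\varepsilon_0,1-\varepsilon_0]$. Put $r=\lceil2/\varepsilon_0\rceil$, $\rho=\varepsilon_0/10$ and $M=\lceil\sqrt{n_0}\rceil$. Choose $c\in(0,1/10]$ with $(1-3c)^{2r}\ge1-\iota/3$.

We claim that some $U$ with $|U|\ge n_0^{1-\iota/3}$ has the following property. For every $U'\subseteq U$ of size at least $|U|^{1-2c}$, at most $|U|^{1-2c}$ vertices of $U$ have density to $U'$ outside $[2\rho,1-2\rho]$.

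Suppose not, and let $U_0$ be the whole vertex set. Given $U_i$, take a violating set $U'$ and a set $Y_i\subseteq U_i$ of $M$ vertices that are all too sparse, or all too dense, to $U'$. Let $U_{i+1}$ consist of the vertices of $U'\setminus Y_i$ with at most $4\rho M$ neighbours, respectively non-neighbours, in $Y_i$. Then
$$|U_{i+1}|\ge|U'|/2-M\ge|U_i|^{1-3c}.$$
After $2r$ steps, $r$ of the sets $Y_i$ are of the same kind. Their union has density at most $4\rho+1/r<\varepsilon_0$ in the graph or its complement, a contradiction.

Pass to an $\eta$-regular subset of $U$ of size $n=\Omega_\eta(|U|)$. A measure $\mu$ on it with $\max\mu\le n^{c-1}$ is an average of uniform measures on sets of size $\lfloor n^{1-c}\rfloor\ge|U|^{1-2c}$. A vertex that does not split $\mu$ has density outside $[2\rho,1-2\rho]$ to at least half of these sets, by weight. There are at most $2|U|^{1-2c}\le n^{1-c}$ such vertices, so the subgraph is rich.

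Finally, $n^{1-c}\ge n_0^{1-\iota}$, so the subgraph is biased under the hypothesis of Theorem 2. Apply Proposition 3 with $2K$. ∎

From now on $G$ is as in Proposition 3. Its density $p$ lies in $[\rho/2,1-\rho/2]$.

A set is *large* if it has at least $n^{1-c/100}$ vertices. A random sequence of vertices, possibly of random length, is *scattered* if each term, conditionally on the earlier terms, takes every value with probability at most $n^{c/4-1}$.

## 3. Correcting many degrees with boundedly many vertices

An *$m$-family* is a set $\mathcal F\subseteq U_1\times\dots\times U_m$, with all $U_i$ large, whose density in this product is at least $(m+1)^{-3K\log n}$. In Lemmas 4 and 6, $P=(v_1,\dots,v_m)$ is a uniformly random member of $\mathcal F$.

**Lemma 4.** For every sufficiently large $m$ there is $\beta>0$ such that, for each $m$-family, all but at most $n^{1-c/2}$ vertices $y$ satisfy
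$$\Pr(d_P(y)\le m/4)\ge\beta\quad\text{and}\quad\Pr(d_P(y)\ge3m/4)\ge\beta.$$

*Proof.* Let $\pi_i(P)$ be the conditional probability of the entry $v_i$ given the earlier entries. For large $m$,
$$\prod_i\pi_i(P)=1/|\mathcal F|\le n^{-m+cm/50}.$$
At least half of the tuples have all $\pi_i\ge1/(2mn)$. For such a tuple, at most $m/4$ indices have $\pi_i>n^{c/2-1}$. Hence there is a set $I$ of at least $3m/4$ indices such that a $2^{-m-1}$ fraction of $\mathcal F$ has $\pi_i\le n^{c/2-1}$ for all $i\in I$.

Start with these tuples. Whenever a proper prefix retains less than a $2^{-m-2}/m$ fraction of its extensions in $\mathcal F$, delete its remaining extensions. The resulting family $\mathcal F'$ has size at least $2^{-m-2}|\mathcal F|$. In $\mathcal F'$, for $i\in I$, the law of $v_i$ given any prefix has maximum at most $n^{c-1}$.

Call $y$ *faulty* for $P\in\mathcal F'$ if it fails to split one of these laws along $P$. Each $P$ has at most $mn^{1-c}$ faulty vertices. So all but $n^{1-c/2}$ vertices $y$ are faulty for only an $o(1)$ fraction of $\mathcal F'$.

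Expose a random member of $\mathcal F'$ entry by entry. With probability at least $\rho^m$, either $y$ is faulty or it is adjacent to every $v_i$ with $i\in I$. The same holds for non-adjacency. ∎

We next show that $d_P(y)$ is rarely confined to one residue class. For a probability measure $\nu$ on an abelian group, let $\nu\circ\nu$ be the law of the difference of two independent samples, and let $\|\nu\|^2=\sum_x\nu(x)^2$. The following is a form of the flattening lemma of Bourgain and Gamburd [5].

**Lemma 5.** For each $g$ there is $C$ with the following property. Suppose $\nu$ is a probability measure on a finite abelian group of exponent dividing $g$, and $\|\nu\circ\nu\|^2\ge\|\nu\|^2/\Lambda$ with $\Lambda\ge2$. Then some coset $x+H$ satisfies
$$\nu(x+H)\ge\Lambda^{-C},\qquad|\operatorname{supp}\nu\cap(x+H)|\ge\Lambda^{-C}|H|,\qquad|H|\le\Lambda^C\|\nu\|^{-2}.$$

*Proof.* Put $s=\|\nu\|^2$ and $A=\{x:s/(100\Lambda)\le\nu(x)\le10\Lambda s\}$. The part of $\nu$ above this range has $\ell^1$-norm at most $1/(10\Lambda)$. The part below it has $\ell^2$-norm at most $0.1\sqrt{s/\Lambda}$.

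By Young's inequality, the restriction $\nu_A$ satisfies $\|\nu_A\circ\nu_A\|\ge0.6\sqrt{s/\Lambda}$. Thus $A$ has at least $\Lambda^{-O(1)}s^{-3}$ additive quadruples, and $\Lambda^{-O(1)}/s\le|A|\le100\Lambda/s$. Balog–Szemerédi–Gowers and polynomial Freiman–Ruzsa give a coset of size at most $|A|$ containing $\Lambda^{-O_g(1)}|A|$ elements of $A$. ∎

The next proof adapts the approximate duality method of Ben-Sasson, Lovett and Ron-Zewi [2]; see also [3] and [4]. The fact that Boolean matrices are automatically biased modulo odd primes is also exploited by Zhao [14].

**Lemma 6.** Let $g\ge3$, or let $g=2$ and $G$ be biased. For all sufficiently large $r$ and $m=2^{2r+1}$, there is $\beta>0$ such that the following holds for every $m$-family. At most $n^{1-c/2}$ vertices $y$ have a residue $z_y$ with
$$\Pr\big(d_P(y)\equiv z_y\bmod g\big)\ge1-\beta.$$

*Proof.* Suppose the set $B$ of such vertices is larger. Put $\tau=c/40$ and $\xi=\rho\tau/(10g\log g)$. We choose $r$ large, then an integer $Q$ large, then $\beta$ small.

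Let $\ell=\lfloor\tau\log n/\log Q\rfloor$ and $M=Q\ell$. Sample $y_1,\dots,y_M\in B$ independently and uniformly, and set
$$x(v)=(a(v,y_i))_{i\le M}\in\mathbb Z_g^M.$$
An *$\ell$-sum* is a sum of $\ell$ standard basis vectors, with repetition allowed.

**Step 1: few linear relations hold on many rows.** We claim that whp the following is true.

> $(*)$ Let $U$ be one of the $U_i$, and let $U'\subseteq U$ have size at least $n^{-\xi}|U|$. Let $\mathcal G$ be a set of $\ell$-sums such that $\langle u-u',x(v)\rangle$ is constant over $v\in U'$ for all $u,u'\in\mathcal G$. Then $|\mathcal G|\le n^{\tau/3}$.

Let $D$ be the set of last nonzero positions of the nonzero differences $u-u'$. Members of $\mathcal G$ are determined by their restrictions to $D$, so $|\mathcal G|\le g^{|D|}$. A failure of $(*)$ therefore gives $s=\lceil\tau\log n/(3\log g)\rceil$ equations of the form $\langle u-u',x(v)\rangle=b$, with distinct last positions, that hold on $U'$.

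There are at most $(2eQ)^\ell\le n^{2\tau}$ different $\ell$-sums, and hence at most $n^{5\tau s}$ such systems. Fix one, and expose $y_1,y_2,\dots$ in order.

Just before the last position $i$ of an equation, consider the vertices of $U$ satisfying the earlier equations. Suppose at least $n^{-\xi}|U|$ remain. Divide them into $g$ classes according to the already exposed part of the new equation. With probability at least $1-n^{-c/2}$, the vertex $y_i$ splits the largest class. In that case the equation removes at least a $\rho/g$ fraction of the remaining vertices.

Since $(1-\rho/g)^{s/2}<n^{-\xi}$, the system holds on $n^{-\xi}|U|$ vertices with probability at most $2^sn^{-cs/4}$. A union bound proves $(*)$.

Define the *bias* of $x\in\mathbb Z_g^M$ to be $b(x)=|M^{-1}\sum_j e^{2\pi ix_j/g}|$. If $g\ge3$, every $x(v)$ has bias at least $b_0=1/2$, because its entries are $0$ or $1$.

If $g=2$ and $G$ is biased, all but $n^{1-c}$ vertices have density at most $1/2-\iota$ to $B$. For large $Q$, Hoeffding's inequality shows that whp all these vertices have $b(x(v))\ge b_0=\iota$. Fix a sample satisfying $(*)$ and the relevant bias bound.

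**Step 2: many rows lie in a small coset.** For at least half of $\mathcal F$, the sum $\sum_ix(v_i)$ is within Hamming distance $2\beta M$ of $(z_{y_j})_j$. For small $\beta$, this ball has at most $n$ points. So, for independent uniform $v_i\in U_i$, the sum takes some value with probability at least $n^{-3K\log(m+1)-2}\ge n^{-14Kr}$.

By Fourier inversion and Hölder's inequality, there is $U=U_i$ such that the law $\mu$ of $x(v)$, for uniform $v\in U$, satisfies $\mathbb E|\widehat\mu|^m\ge n^{-14Kr}$.

Put $\nu_0=\mu$ and $\nu_{j+1}=\nu_j\circ\nu_j$. The norms $\|\nu_j\|$ are non-increasing, and $\|\nu_{2r}\|^2=\mathbb E|\widehat\mu|^m$. Thus some $j\in[r,2r)$ has $\|\nu_{j+1}\|^2\ge n^{-14K}\|\nu_j\|^2$. Lemma 5 gives a subgroup $H_0$ of order $n^{O_r(1)}$ with a coset of $\nu_j$-measure at least $n^{-14CK}$.

Denote projection modulo $H_0$ by a bar. Then $\|\bar\nu_j\|^2\ge n^{-28CK}$, so some $j'<j$ has $\|\bar\nu_{j'+1}\|^2\ge n^{-28CK/r}\|\bar\nu_{j'}\|^2$. Lemma 5 in the quotient gives a subgroup $H_1\supseteq H_0$ with a coset of $\nu_{j'}$-measure at least $n^{-28C^2K/r}\ge n^{-\xi/2}$.

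Since $\nu_{j'}$ is an average of translates of $\mu$, some coset of $H_1$ has $\mu$-measure at least $n^{-\xi/2}$. Moreover $|H_1|\le n^A$, for a constant $A$ independent of $Q$ and $\beta$.

**Step 3: a coset with many biased vectors.** Let $\lambda_0$ be $\mu$ conditioned on this coset and on $b(x)\ge b_0$. The conditioning event has measure at least $n^{-\xi/2}/2$.

For independent identically distributed $x,x'$, Cauchy–Schwarz gives $\mathbb E\,b(x-x')\ge(\mathbb E\,b(x))^2$. Put $b_{i+1}=b_i^2/2$, and let $\lambda_{i+1}$ be $\lambda_i\circ\lambda_i$ conditioned on $b(x)\ge b_{i+1}$. This event has probability at least $b_{i+1}$, so
$$\lambda_{i+1}\le(\lambda_i\circ\lambda_i)/b_{i+1}.\tag{1}$$

Each $\lambda_i$ is supported on a coset of $H_1$, so $\|\lambda_i\|^2\ge n^{-A}$. Hence some $i\le8CA/\xi$ has $\|\lambda_{i+1}\|^2\ge n^{-\xi/(8C)}\|\lambda_i\|^2$. By (1), Lemma 5 applies to $\lambda_i$ with $\Lambda=n^{\xi/(4C)}$.

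We obtain a coset $x_0+H$ of $\lambda_i$-measure at least $n^{-\xi/4}$, in which at least an $n^{-\xi/4}$ fraction of the vectors have bias at least $b_i$. Applying (1) repeatedly shows that some coset of $H$ has $\mu$-measure at least $n^{-\xi}$. Let $U'$ be the set of $v\in U$ with $x(v)$ in that coset.

**Step 4: contradiction.** Let $u,u'$ be independent sums of $\ell$ uniformly random basis vectors. Expanding $b(x)^{2\ell}$ and averaging over $x_0+H$ gives
$$\Pr(u-u'\in H^\perp)\ge n^{-\xi}b_i^{2\ell}.$$
So some coset of $H^\perp$ contains $u$ with at least this probability.

A representation of a given $\ell$-sum uses at most $\ell/2$ indices outside its support, and at most $\ell$ indices altogether. Each value of $u$ therefore has probability at most $(2eQ)^{\ell/2}Q^{-\ell}\le3^\ell Q^{-\ell/2}$.

For large $Q$, our coset of $H^\perp$ thus contains at least $n^{-\xi}(b_i^2/3)^\ell Q^{\ell/2}>n^{\tau/3}$ different $\ell$-sums. This contradicts $(*)$. ∎

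**Lemma 7 (correctors).** There is $\gamma>0$ such that, for every integer $R\ge1$, there is a positive even integer $t=t(R)=O(R)$ with the following property.

Given large sets $U_1,\dots,U_t$ and a list $Y$ of at most $2K\log n$ vertices, there are integers $z_y\in[0,t]$, for $y\in Y$, such that the following holds for any scattered sequence $X$ of length at most $\gamma\log n$. Whp, for all integers $e_x\in[-R,R]$, some $P\in\prod_iU_i$ satisfies
$$d_P(y)=z_y\quad(y\in Y),\qquad d_P(x)-t/2-e_x\in\{0,1\}\quad(x\in X).$$
If $G$ is biased, $\{0,1\}$ may be replaced by $\{0\}$.

*Proof.* Choose an even $m_1$ for which Lemma 4 holds. Choose an even $m_2$ for which Lemma 4 holds and Lemma 6 holds for every applicable $g\le m_1$. Let $m=m_1+m_2$, and let $\beta$ be valid in all these applications. Call a value of $d_P(y)$ *popular* for a family if it has probability at least $\beta/(m+1)$.

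A *unit* is a pair consisting of an $m_1$-family and an $m_2$-family. Let $A_y\subseteq[0,m]$ be the sumset of their two sets of popular values at $y$. For all but $O(n^{1-c/2})$ vertices $y$,
$$\min A_y\le m/4,\qquad\max A_y\ge3m/4,\qquad\gcd(A_y-A_y)\le2.\tag{2}$$
Indeed, Lemma 4 gives the first two statements and bounds the gcd by $m_1$. Lemma 6 then excludes the values $3,\dots,m_1$. In the biased case it also excludes $2$.

There is a constant $r_0$ such that the $r_0$-fold sumset of any set satisfying (2) contains an $(m+1)$-term progression whose difference is that gcd. Put $r=2^{m+1}r_0+4R$ and $t=rm$.

Among any $r$ sets satisfying (2), some $r_0$ coincide and supply such a progression. The sumset of the others has gaps at most $m$, minimum at most $t/4$, and maximum at least $3(t-r_0m)/4$. Thus, for every integer $z$ with $|z-t/2|\le R$, the full sumset contains $z$ or $z+1$. In the biased case it contains $z$.

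Divide the $t$ positions into $r$ groups of size $m_1$ and $r$ groups of size $m_2$. In each group, restrict to the most common vector $(d_P(y))_{y\in Y}$. This gives $r$ units, and we let $(z_y)$ be the sum of these vectors.

Now process $X$ in order. At $x$, choose popular values with the required total, and restrict each family accordingly. If $\gamma$ is small, each family shrinks by a total factor of at most $n$, so it remains an $m_1$- or $m_2$-family. Also, over all choices of $(e_x)$, it has at most $(m+1)^{\gamma\log n}\le n^{c/8}$ possible states, determined by the earlier terms of $X$.

The next term violates (2) for some possible state with probability $O_R(n^{c/8}n^{1-c/2}n^{c/4-1})=O_R(n^{-c/8})$. So whp the process succeeds for every $(e_x)$. ∎

## 4. An absorber

**Lemma 8.** For $0<\delta\le c/(400\log(1/\rho))$ there is $\kappa'>0$ such that the following holds for every even $t\ge4$ and every $\varepsilon>0$, provided $\eta$ is small enough.

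There are integers $k\in[K\log n,2K\log n]$, $w'\le\delta\log n$ and $o_1,\dots,o_k\in[0,w']$, an even integer $d$, and vertex sets $C_1,\dots,C_k,T_1,\dots,T_t$ of size at least $2n^{1-c/100}$, with these properties.

**(a)** The sets $T_a$ are disjoint from each other and from all $C_i$. Every vertex $u$ in any of the $k+t$ sets satisfies $\sum_i|N(u)\cap C_i|/|C_i|=pk\pm\varepsilon k$.

**(b)** We have $d=p(k+w')\pm\varepsilon k$, and $o_i=pw'\pm\varepsilon k$ for all but $\varepsilon k$ indices $i$.

**(c)** Let $f\in\mathbb Z^t$ have even sum and satisfy $\|f-pw'\mathbf1\|_2\le\kappa'k$. Then there is a set $W'$ of $w'$ vertices, disjoint from the $k+t$ sets, such that:

- each vertex of $C_i$ has $o_i$ neighbours in $W'$;
- each vertex of $T_a$ has $f_a$ neighbours in $W'$;
- for any list $P$ consisting of one vertex from each of the $k+t$ sets, every $u\in W'$ has $d_P(u)+d_{W'}(u)=d$.

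*Proof.* We may assume $\varepsilon$ is small in terms of $t$ and $\rho$, and it suffices to obtain errors $O(\varepsilon k)$. Choose $\alpha=\alpha(\rho)\in(0,1/2)$ with binary entropy less than $\frac12\log\frac1{1-\rho}$. Put $h=\lceil4t/\alpha\rceil$. Let $q$ be a sufficiently large constant, and let $w\in[\frac\delta2\log n,\delta\log n]$ be a multiple of $qh$.

**A well-distributed pool.** We build an ordered set $W$ from $q$ *pieces* of size $w/q$, subject to three requirements:

- each piece induces a disjoint union of copies of $K_h$;
- each piece lies in a single atom of the earlier pieces;
- each vertex splits all atoms of the preceding vertices.

The last requirement keeps all atoms of size at least $\rho^wn\ge n^{1-c/400}$.

Every set of at least $n/\log n$ vertices contains a possible next piece. To see this, take its largest intersection $U$ with an atom. Choose the vertices one at a time in $U$, with the required adjacencies, so that each splits all current atoms both in $V$ and in $U$. At each step at least $\rho^w|U|$ vertices have the required adjacencies, and at most $2^{w+1}n^{1-c}+w$ are forbidden.

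Hence disjoint possible next pieces cover all but $o(n)$ vertices. Choose one of them uniformly at random. When $W$ is complete, let $B_1,\dots,B_q$ be the atoms containing $q$ independent uniform vertices. Let $\pi$ be the average of the uniform measures on the $B_i$. Let $\omega$ be the average of $\pi$ and the uniform measures on $V$ and on $W$.

Consider the nonnegative quantity
$$\Theta=\mathbb E_{v_1,\dots,v_4\sim\omega}\prod_{i\in\mathbb Z_4}(a(v_i,v_{i+1})-p).$$
Except with probability $O(1/q)$, no piece or atom index is used twice in sampling the four vertices. In that case their joint law, averaged over the construction, is within $o(1)$ of uniform. Thus $\mathbb E\Theta\le4\eta+O(1/q)+o(1)$, and we can fix an outcome with $\Theta\le\varepsilon^{16}$.

Two applications of Cauchy–Schwarz show that every measure $\nu\le3\omega$ satisfies $\mathbb E_{v\sim\omega}|\nu(N(v))-p\nu(V)|\le3\varepsilon^4$. Consequently,
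$$|\nu(N(v))-p\nu(V)|\le\varepsilon\tag{3}$$
outside a set of measure at most $\varepsilon^2$ under each of the three measures defining $\omega$.

Let $V^*$ be the set where (3) holds for $\nu=\pi$, and put $W_0=W\cap V^*$. Call a pattern on $W_0$ *heavy* if at least $2^{-w-2}n$ vertices of $V^*$ have it. Heavy patterns account for at least $n/4$ vertices, and each pattern accounts for at most $(1-\rho)^{w/2}n$.

By Sauer–Shelah, the heavy patterns shatter a set $W_1\subseteq W_0$ of size at least $\alpha w$. So **every pattern on $W_1$ occurs on at least $2n^{1-c/100}$ vertices of $V^*\setminus W$.**

**Gadgets.** From each copy of $K_h$ with at least $2t$ vertices in $W_1$, take an ordered $2t$-clique in $W_1$. These cliques cover at least $\alpha^2w/5$ vertices.

The *type* of a vertex of $W$ records its piece, its adjacency to each later piece, and its adjacency to each $B_i$. There are boundedly many types. Put $H=(2t)!$. After discarding $O(1)$ cliques, group the rest into *gadgets*, each consisting of $4H$ cliques with the same sequence of types. Divide each gadget into two halves of $2H$ cliques.

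A *selection* from a gadget is a set using each of the $2t$ clique positions exactly $H$ times. For every $s\in[t,2t]$, each half contains a selection inducing disjoint copies of $K_s$. To obtain it, repeat the sequence $1,\dots,2t$ exactly $H$ times, cut it into intervals of length $s$, and take each interval from a different clique.

The set $W'$ will consist of one selection from each gadget. The number of its vertices of each type does not depend on the selections. Therefore neither does the degree of a vertex of $B_i$ into $W'$. Likewise, the number $m(u)$ of neighbours of $u\in W$ in $W'$ outside its own piece depends only on the type of $u$.

Apply (3) to $\nu=1_{W'}/w$ for one choice of selections. Discard every gadget containing an exceptional vertex; this removes at most $8tH\varepsilon^2w\le\varepsilon w$ vertices. Also discard each $B_i$ that is exceptional for this $\nu$, or has more than an $\varepsilon$ fraction outside $V^*$. At most $2\varepsilon q$ atoms are lost.

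Let $w'\ge\alpha^2w/24$ be the resulting size of $W'$. All vertices in the remaining gadgets and atoms have $pw'\pm O(\varepsilon w)$ neighbours in $W'$.

**The sets $C_i$.** List the remaining sets $(B_i\cap V^*)\setminus W$ equally often, to obtain $k_0$ sets with $K\log n\le k_0\le K\log n+q$. For a gadget vertex $u$, let $F(u)$ be $m(u)$ plus the number of listed sets complete to $u$. This depends only on the type of $u$. Since $u\in V^*$, it equals $p(k_0+w')\pm O(\varepsilon k_0)$.

Let $F^*$ be the least odd integer that is at least $\max F$. For each integer $\ell\in(\min F,F^*]$, add one more set: the vertices of $V^*\setminus W$ whose neighbours among the gadget vertices are exactly those with $F(u)<\ell$.

This adds $O(\varepsilon k_0)$ sets and raises the count $F(u)$ to $F^*$ for every $u$. These are the sets $C_1,\dots,C_k$. Their adjacencies to gadget vertices depend only on types, so the numbers $o_i$ are well defined. Put $d=F^*+2t-1$. Then (b) holds, and the estimate in (a) holds throughout $V^*$.

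**The sets $T_a$.** We define $T_a\subseteq V^*\setminus W$ by prescribing its pattern on the gadgets. A selected vertex in a copy of $K_s$ will have degree $d$ exactly when it is complete to $2t-s$ of the sets $T_a$. Each gadget receives two options, one in each half.

For each pair $a\ne b$, reserve $\lceil\sqrt w\rceil$ *special* gadgets. The second option of such a gadget is a selection with $s=3t/2$. The first is obtained in the same way but with one cut moved, creating cliques of sizes $s+1$ and $s-1$. These options need $t^2H$ and $t^2H-2$ adjacencies to the sets $T_1,\dots,T_t$, respectively.

In each option, assign these adjacencies to successive vertices by cycling through an ordering of $[t]$ that ends with $a,b$. Switching from the first option to the second then adds $\mathbf e_a+\mathbf e_b$ to the degree vector of $(T_1,\dots,T_t)$.

Give each other gadget a label $(\varphi,\varphi')\in\{0,1\}^t\times\{0,1\}^t$. Up to rounding, use the frequencies given by independent Bernoulli$(p)$ coordinates. Its two halves have patterns $\varphi$ and $\varphi'$ to the sets $T_a$. Its options are selections with $s=2t-|\varphi|$ and $s=2t-|\varphi'|$.

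A gadget labelled $(0,\mathbf e_a)$ has two vertices of the same type that are distinguished by $T_a$, but by no other $T_b$ and no $C_i$. This gives the disjointness in (a).

Keep the special gadgets in their first options. The convex hull of the attainable degree vectors has, in each unit direction $x$, support function
$$\langle pw'\mathbf1,x\rangle+\tfrac12w'\,\mathbb E|\langle\varphi-\varphi',x\rangle|+O(\sqrt w).$$
By Jensen's and Khintchine's inequalities, the expectation is at least $\sqrt2\,p(1-p)$. So the hull contains the ball of radius $\rho w'/8$ about $pw'\mathbf1$.

There are boundedly many labels, so every point of the hull is within some constant $M$, in each coordinate, of an attainable vector. All attainable vectors have even sum.

Choose $\kappa'$, independently of $t$ and $\varepsilon$, so that $\kappa'k\le\rho w'/9$. Given $f$, approximate $f-3M\mathbf1$ in this way. The difference between $f$ and the approximation has even sum and entries in $[2M,4M]$. It is therefore a sum of boundedly many vectors $\mathbf e_a+\mathbf e_b$ with $a\ne b$, which the special gadgets supply. ∎

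## 5. Proof of Proposition 3

### Constants and setup

Put $s=\lfloor c\log n/(24\log(1/\rho))\rfloor$. Choose $\sigma\in(0,1/4)$ so that the binary entropy of $3\sigma/2$ is less than $\log\frac1{1-\rho}$. Choose a constant $\kappa\in(0,1)$ with $4\kappa\le\sigma s/(2K\log n)$ for large $n$. Then choose the remaining constants in this order:

1. a sufficiently small $\zeta>0$, and then $\delta\le\zeta$ and $\kappa'$ as in Lemma 8;
2. a sufficiently large integer $L$, and $\lambda=\kappa/(24(L+1))$;
3. a sufficiently large even integer $R$, together with
$$J=R^2,\quad\theta=e^{-\lambda R/4},\quad t_1=t(R),\quad t_0=t(R+Jt_1),\quad t=t_0+Jt_1=O(R^3);$$
4. sufficiently small $\varepsilon$, and then $\eta$.

Apply Lemma 8. Choose $y_i\in C_i$ independently and uniformly, and put $Y=(y_1,\dots,y_k)$. By (a) and Hoeffding's inequality, whp
$$d_Y(v)=pk\pm2\varepsilon k\tag{4}$$
for every $v\in Y$, and for all but an $o(1)$ fraction of each $C_i$ and each $T_a$.

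Split $Y$ into nearly equal parts $Y_1,\dots,Y_J$, and put $Y_0=\emptyset$. Divide the sets $T_a$ into a block $0$ of size $t_0$ and blocks $1,\dots,J$ of size $t_1$. For $T_a$ in block $j$, let
$$U_a=\{v\in T_a:|d_{Y\setminus Y_j}(v)-pk|\le2k/J\}.$$
This set depends only on $Y\setminus Y_j$, and whp it is large. Lemma 7, applied to block $j$ and the list $Y\setminus Y_j$, gives numbers $z_y^j$. For $y\in Y_j$, set $z_y^j=t_1/2$.

We maintain a list $S=(u_1,\dots,u_k)$ with $u_i\in C_i$. Initially $S=Y$, and we replace one entry at a time by a *new* vertex. The *error* of position $i$ is
$$x_i=d_S(u_i)+o_i-d+\begin{cases}\sum_{j=0}^Jz_{y_i}^j&\text{if }u_i\text{ is original},\\ t_0/2&\text{if }u_i\text{ is new}.\end{cases}$$

**Lemma 9 (balancing).** Whp, at most $\theta k$ replacements make $|x_i|\le R$ for all $i$. The new vertices can be chosen to form a scattered sequence conditionally on $Y$.

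*Proof.* Each new vertex will be uniform in a set of size at least $n^{1-c/4}$ determined by the past. We halt if no such choice is available, or after $\theta k$ steps. The sequence is therefore scattered.

**Prescribing neighbourhoods.** A *profile set* is specified by an index $j$, a set $I\subseteq[k]$, integer weights $|\omega_i|\le k/(\zeta s)+1$ for $i\in I$, and prescribed values of
$$\sum_{i\in I}a(y_i,v)\quad\text{and}\quad\sum_{i\in I}\omega_ia(y_i,v).$$
It consists of the vertices $v\in C_j$ giving those values. Whp the following holds.

> $(**)$ Let $A$ be a profile set of size at least $n^{1-c/8}$. Let $Z$ be a list of at most $3s$ vertices taken from the new vertices and the $y_i$ with $i\notin I$. After deleting at most $L$ entries from $Z$, every pattern on the remaining list $Z'$ occurs on between $\rho^{|Z'|}|A|$ and $(1-\rho)^{|Z'|}|A|$ vertices of $A$.

To prove this, fix the specification of $A$ and the indices of $Z$. There are $2^{O(k)}$ choices, with a constant independent of $L$. Expose the original vertices outside $Z$, then those in $Z$, then the new vertices in order.

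Keep an entry of $Z$ if it splits every atom, inside $A$, of the entries already kept. These atoms have size at least $\rho^{3s}|A|\ge n^{1-c/4}$. So each entry is rejected with conditional probability at most $2^{3s}n^{1-c}n^{c/4-1}\le n^{-c/2}$. At least $L$ rejections have probability at most $(3s)^Ln^{-cL/2}$. For large $L$, a union bound proves $(**)$.

Assume (4) and $(**)$. All errors will stay at most $2\zeta k$ in absolute value, so that $d_S(u_i)=pk+O(\zeta k)$.

**The potential.** Let
$$\Phi=\min_{\tau\in\mathbb R}\sum_i\cosh(\lambda(x_i-\tau)).$$
At the minimising $\tau$, put $g_i=\sinh(\lambda(x_i-\tau))$ and $\Gamma=\sum_i|g_i|$. Then $\sum_ig_i=0$ and $\Phi-k\le\Gamma\le\Phi$.

Let $X$ consist of the $s$ positions with the smallest errors and the $s$ positions with the largest errors. Let $N$ consist of the other positions holding new vertices, and let $I$ consist of the rest. Outside $X$ we have $|g_i|\le\Gamma/s$.

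Since $\sum_ig_i=0$, the sum of the top $s$ values of $g$ exceeds the sum of the bottom $s$ values by at least $s\Gamma/k$. By convexity, for $2\sigma s\le r\le(2-2\sigma)s$, the sum of the $r$ smallest values on $X$ is at most
$$\frac r{2s}\sum_{i\in X}g_i-4\kappa\Gamma.\tag{5}$$

**A replacement.** For $i\in I$, let $\omega_i$ be a nearest integer to $g_ik/(\zeta\Gamma)$, or $0$ if $\Gamma=0$. These weights divide each $C_j$ into $O(k^2)$ profile sets. Write $d_X$ and $d_I$ for degrees into the corresponding sublists of $S$. Call $v_0\in C_j$ *typical* if:

- its profile set $A$ has size at least $n^{1-c/8}$;
- $d_S(v_0)=pk\pm\zeta k$;
- $3\sigma s\le d_X(v_0)\le(2-3\sigma)s$.

All but an $o(1)$ fraction of $C_j$ is typical. The first condition follows by counting, and the second from (4). The third follows from the choice of $\sigma$ and the upper bound in $(**)$, applied to $C_j$ itself.

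Given a typical $v_0\in C_j$ and an integer target $|x^*|\le3\zeta k$, define $r$ by
$$d_I(v_0)+r+o_j+t_0/2-d=x^*.$$
Then $r=d_X(v_0)+O(\zeta k)$, so (5) applies.

Prescribe adjacency to the $r$ positions of $X$ with the smallest errors, and non-adjacency to the rest of $X\cup N$. By $(**)$, after dropping at most $L$ of these requirements, at least $n^{1-c/4}$ vertices of $A$ satisfy them. Replace $u_j$ by a uniformly random such vertex $v$.

The new error at $j$ is $x^*\pm(L+1)$. Every other error changes by $\Delta_i=a(u_i,v)-a(u_i,u_j)$. By (5) and the definition of $A$,
$$\sum_{i\ne j}g_i\Delta_i\le E(j,v_0)-4\kappa\Gamma+O(\zeta\Gamma)+(L+1)\|g\|_\infty,$$
where
$$E(j,v_0)=\sum_{i\in I}g_ia(u_i,v_0)+\frac{d_X(v_0)}{2s}\sum_{i\in X}g_i-\sum_ig_ia(u_i,u_j).$$

Suppose $j\in[k]$ and then $v_0\in C_j$ are chosen uniformly. Each $u_i$ is adjacent to $v_0$ with probability $p\pm\varepsilon$, and to $u_j$ with probability $p+O(\zeta)$. Hence the mean of $E$ is $-p\sum_{i\in N}g_i+O(\zeta\Gamma)=O(\zeta\Gamma)$. Also $|E|\le3\Gamma$. Since $\zeta$ is small, some $j$ and some typical $v_0$ therefore guarantee
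$$\sum_{i\ne j}g_i\Delta_i\le-3\kappa\Gamma+(L+1)\|g\|_\infty.\tag{6}$$

**Reducing steps.** We claim that if $\Phi>2k$, some replacement multiplies $\Phi$ by at most $1-\lambda\kappa/4$ and changes the error at the replaced position by at most $h_0=\lceil1/\lambda\rceil+2L+2$. Note that $\Gamma\ge\Phi/2$. It suffices to estimate the new potential at the old $\tau$.

Suppose first that $\|g\|_\infty\le\kappa\Gamma/(2L+2)$. Use (6), with $x^*=x_j$. For $\Delta\in\{0,\pm1\}$,
$$\cosh(z+\lambda\Delta)\le(1+\lambda^2)\cosh z+\Delta\sinh\lambda\sinh z.$$
The $j$th term grows by at most $2\lambda(L+1)(\|g\|_\infty+1)\le\lambda\kappa\Gamma+2$. So $\Phi$ changes by at most $\lambda^2\Phi-\lambda\kappa\Gamma+2\le-\lambda\kappa\Phi/4$.

Otherwise some $|g_j|\ge\kappa\Phi/(4L+4)$, a quantity tending to infinity. Take the target $x^*$ obtained by moving $x_j$ towards $\tau$ by $\lceil1/\lambda\rceil+L+1$. This at least halves the $j$th term, while the other terms grow by at most $2\lambda\Phi$ in total. The claim follows from the choice of $\lambda$.

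We now run three stages. A replacement that changes its own error by $h$ changes $\sum_ix_i$ by $2h\pm t$.

**Stage 1: centre the errors.** Replace the at most $\varepsilon k$ positions excluded in (b), with target $0$. By (b) and (4), all errors are now $O(\varepsilon k)$.

Next replace distinct positions, shifting each error by $\lfloor\sqrt\varepsilon k\rfloor$ against the sign of $\sum_ix_i$, until $|\sum_ix_i|\le k$. This takes $O(\sqrt\varepsilon k)$ steps and leaves all errors $O(\sqrt\varepsilon k)$.

Every later step changes $\sum_ix_i$ by $O(R^3)$. Since $\theta R^3$ is small, $|\sum_ix_i|\le2k$ from now on.

**Stage 2: reduce the potential.** Perform reducing steps until $\Phi\le2k$. This takes $O(\sqrt\varepsilon k)$ steps, during which all errors remain $O(\sqrt\varepsilon k)$.

**Stage 3: remove the remaining large errors.** Whenever $\Phi\le3k$, Jensen's inequality gives $|\tau|\le3/\lambda$, and therefore
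$$\sum_ie^{\lambda|x_i|}\le125k.\tag{7}$$

While some $|x_j|>R$, perform the following round. Replace $u_j$, moving its target error $R/2$ towards zero. This does not increase the $j$th term of $\Phi$, so now $\Phi\le2e^\lambda k\le3k$. Then use at most $\lceil4/\kappa\rceil$ reducing steps to restore $\Phi\le2k$.

To count the rounds, let $\Psi=\sum_i\max(|x_i|-R/2,0)$. By (7), $\Psi=O(e^{-\lambda R/2}k)$, and fewer than $\sigma s$ positions have $|x_i|\ge R/2$. At these positions, every replacement prescribes non-adjacency if the error is positive and adjacency if it is negative.

Thus, apart from the replaced position, at most $L$ terms of $\Psi$ increase in any step, each by at most $1$. A round changes $\Psi$ by at most
$$-R/2+2L+1+\lceil4/\kappa\rceil(L+h_0)\le-1.$$
The three stages together take $O\big((\sqrt\varepsilon+e^{-\lambda R/2})k\big)<\theta k$ steps. ∎

### Completing the subgraph

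For $j\ge1$, the sequence $Y_j$ is scattered conditionally on $Y\setminus Y_j$. The sequence of new vertices is scattered conditionally on $Y$. All these sequences have length at most $\gamma\log n$. So whp the conclusion of Lemma 7 holds for every block, and all original and new vertices are distinct. Fix such an outcome in which Lemma 9 also succeeds.

For $j\ge1$, choose a tuple $P_j$ from block $j$, taking $e_{y_i}=-x_i$ for each surviving $y_i\in Y_j$. Then choose $P_0$ from block $0$, taking
$$e_{u_i}=-x_i-\sum_{j\ge1}d_{P_j}(u_i)$$
for each surviving new vertex $u_i$. These numbers have absolute value at most $R+Jt_1$. Discarded vertices receive target $0$.

Let $T=(v_1,\dots,v_t)$, with $v_a\in U_a$, be the union of these tuples. By the definition of the errors,
$$d_S(u_i)+d_T(u_i)+o_i\in\{d,d+1\}\quad\text{for every }i.\tag{8}$$
In the biased case the value is always $d$.

Put $f_a=d-d_S(v_a)-d_T(v_a)$. The definition of $U_a$, property (b), and the bound $\theta k$ on the number of replacements give $f_a=pw'\pm4k/J$. Hence
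$$\|f-pw'\mathbf1\|_2\le4k\sqrt t/J=O(k/\sqrt R)\le\kappa'k/2.$$

If $\sum_af_a$ is odd, increase $f_1$ by $1$. Take $W'$ from Lemma 8(c). Every degree in $G[S\cup T\cup W']$ is then $d$ or $d+1$, and this graph has at least $K\log n$ vertices.

In the biased case, increasing $f_1$ would produce a graph with exactly one vertex of odd degree, since $d$ is even. That is impossible, so no increase occurs and the graph is $d$-regular. This proves Proposition 3, and with it Theorems 1 and 2. ∎

**Remark.** The only obstacle to exact regularity in this proof is the case $g=2$ of Lemma 6. If adjacency is given by a bilinear form over $\mathbb F_2$ of rank $O(\log n)$, then fixing the sum of a tuple $P$ costs only a polynomial factor and fixes the parity of every $d_P(y)$. The full conjecture would need a further argument for such structures.
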